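\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tpi}{\tilde\pi}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\OC}{OC}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\coh}{coh}
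\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the Fukaya categories of complete intersections of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the Fukaya category of every smooth complete intersection of general type and of dimension at least two in a projective space with a category of matrix factorizations on a toric Calabi--Yau stack, by deforming a mirror equivalence for the complement of the coordinate hyperplanes.
\end{abstract}

\maketitle

\section{Mirrors from crepant resolutions}

Throughout, $\Lambda$ is the Novikov field over $\bC$ with parameter $T$. Take a smooth complete intersection $X\subset\bC P^d$ of degrees $a_1,\dots,a_r\ge2$, with the Fubini--Study form for which a line has area one. We assume
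\begin{align}\label{eq:assume}
n:=d-r\ge2,\qquad N:=a_1+\dots+a_r-d-1>0.
\end{align}
The second inequality says that $X$ is of general type. We write $\cF(X)$ for the split-closed derived $\bZ/2\bZ$-graded Fukaya category of \cite{AFOOO}, built from spin Lagrangian submanifolds with weak bounding cochains, with trivial bulk and background classes. That construction starts from a finite collection of objects. Our statements hold for every collection containing the objects constructed below.

The toric variety
\begin{align}
\overline Z:=\{y_0\cdots y_d=t_1^{a_1}\cdots t_r^{a_r}\}\subset\mathbb A^{d+1+r}
\end{align}
is Gorenstein of dimension $n+2r$. Let $Z\to\overline Z$ be a projective crepant resolution by a smooth toric Deligne--Mumford stack. For a function $W$ on $Z_\Lambda$, let $\mf_0(Z,W)$ be the idempotent completion of the dg category of matrix factorizations of $W$ supported over the origin of $\overline Z$.

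\begin{theorem}\label{th:main}
Assume \eqref{eq:assume}. There are constants $c_0\in\bC^\times$ and $c_k\in\bC$ such that the function
\begin{align}\label{eq:W}
W=c_0Ty_0+y_1+\dots+y_d-t_1-\dots-t_r+\sum_{0<kN<n}c_kT^kt_1^{1+kN}
\end{align}
satisfies
\begin{align}
\cF(X)\simeq\mf_0(Z,W)
\end{align}
as $\Lambda$-linear $\bZ/2\bZ$-graded $A_\infty$-categories. This category is smooth and proper, and the closed-open map $\QH^*(X)\to\HH^*(\cF(X))$ is an isomorphism.
\end{theorem}

We do not determine the constants. They disappear once $\cF(X)$ is regarded as a $\bZ$-graded category, without a chosen $2$-periodicity.

\begin{corollary}\label{cor:sg}
As a $\Lambda$-linear $\bZ$-graded $A_\infty$-category, $\cF(X)$ is equivalent to the idempotent-completed singularity category of the hypersurface $\{y_0+\dots+y_d=t_1+\dots+t_r\}$ in $Z_\Lambda$.
\end{corollary}

The function $\sum y_i-\sum t_j$ is the potential of Hori and Vafa \cite{HV}, and mirrors of this kind for varieties of general type are proposed in \cite{AAK,GKR}. If $r=1$, one may take for $Z$ a finite quotient stack of $\mathbb A^{n+2}$, with $y_i=x_i^{a_1}$ and $t_1=x_0\cdots x_d$. The last sum in \eqref{eq:W} is then empty exactly when $a_1>2n+1$. This is the range in which Ueda \cite{Ue} proves homological mirror symmetry for the balanced Fukaya category. Calabi--Yau and Fano hypersurfaces are treated in \cite{Sh1,Sh2}, Batyrev pairs in \cite{GHHPS}, and curves of higher genus in \cite{Se1,Ef}. We know of no earlier result under \eqref{eq:assume} with $r\ge2$.

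The proof follows the strategy of Seidel \cite{Se2} and Sheridan \cite{Sh1,Sh3}, which is to compute the category of an affine part and then identify its deformation. Any two choices of $Z$ are connected by crepant toric wall-crossings. These give equivalences of factorization categories which are linear over $\cO(\overline Z)$ \cite{BFK}, so it suffices to treat one resolution.

\section{Skeleta from piecewise linear functions}

Put $I=\{0,\dots,d\}$ and $M=\{m\in\bZ^I\mid\sum m_i=0\}$, and let $v_i\in M^\vee$ be the $i$-th coordinate. Since $r\le d+1\le\sum a_j$, we can choose a partition $I=I_1\sqcup\dots\sqcup I_r$ into non-empty sets and integers $h_i\ge1$ with $\sum_{i\in I_j}h_i=a_j$. Let $A_j\subset M$ be the set of non-zero vectors of the form $a_je_i-\sum_{i'\in I_j}h_{i'}e_{i'}$ with $i\in I$, and put $A=\bigcup A_j$. The convex function
\begin{align}
\varphi_j(\xi):=\max\Bigl(0,\ \max_{i\in I_j}(-\xi_i/h_i)\Bigr),\qquad\xi\in M_\bR,
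\end{align}
is $1$ on $A_j$ and $0$ on the rest of $A$. The variety $\overline Z$ is defined by the cone
\[
K=\{(\xi,k)\in M_\bR\times\bR^r\mid k_j\ge\varphi_j(\xi)\text{ for all }j\},
\]
where $t_j$ is the functional $k_j$, and $y_i$ is $\xi_i+h_ik_j$ for $i\in I_j$. The extremal rays of $K$ are spanned by the $(m,e_j)$ with $m\in A_j$, and by the $(0,e_j)$ with $|I_j|=1$. The graph of $(\varphi_1,\dots,\varphi_r)$ is a union of faces of $K$, so the domains of linearity of $\sum\varphi_j$ form a complete fan whose rays are spanned by $A$. A generic small perturbation $\nu\colon A\to\bR$ of the constant $1$ extends to a strictly convex function on a simplicial refinement $\Sigma$ with the same rays. For $m\in A$, let $\pi_m$ be the function which is linear on the cones of $\Sigma$ and satisfies $\pi_m(m')=\delta_{mm'}$ for $m'\in A$. Then $\varphi_j=\sum_{m\in A_j}\pi_m$.

Let $Y$ be the toric stack of the stacky fan $(\Sigma,A)$, let $\partial_j$ be the sum of its toric divisors indexed by $A_j$, and set
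\begin{align}
Y_0:=\partial_1\cap\dots\cap\partial_r,\qquad Z:=\operatorname{Tot}\bigoplus_j\cO_Y(-\partial_j).
\end{align}
Then $Z$ is a crepant resolution of $\overline Z$, and the fiber over the origin is the zero section $Y$ as a set. The function $t_j$ is the product of the $j$-th fiber coordinate and the equation of $\partial_j$.

For small $\tau>0$, consider the functions $\zeta_m=\tau^{\nu(m)}z^m$ on the torus $\operatorname{Hom}(M,\bC^\times)\subset\bC P^d$, and put
\begin{align}
X^\circ:=\{f_1=\dots=f_r=1\},\qquad f_j:=\sum_{m\in A_j}\zeta_m.
\end{align}
The closure of $X^\circ$ is a complete intersection of degrees $a_1,\dots,a_r$. It is transverse to all coordinate strata, because $\nu$ induces a triangulation of the Cayley polytope \cite[Chapter 10]{GKZ}. By Moser's theorem we may take it to be $X$. Let $D_i\subset X$ be the $i$-th coordinate hyperplane section. We grade $X^\circ$ by the residue of $d\log z/\prod_j(f_j-1)$, which vanishes to order $h_i-1$ along $D_i$.

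\begin{proposition}\label{pr:large}
There are line bundles $E_1,\dots,E_s$ on $Y$, which split-generate $\perf Y$ and span $K_0(Y)$, and graded Lagrangian integral homology spheres $L_1,\dots,L_s$ in $X^\circ$, with the following properties.
\begin{enumerate}
\item The full subcategory of the exact Fukaya category of $X^\circ$ on the $L_a$ is quasi-isomorphic to the full subcategory of $\perf Y_0$ on the $E_a|_{Y_0}$.
\item The $L_a$ split-generate every closed graded exact spin Lagrangian in $X^\circ$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition. The wrapped Fukaya category of $X^\circ$ is computed for hypersurfaces in \cite{GS1,Zh}, and for Batyrev--Borisov complete intersections, which have $N=0$, in \cite{Ko}. A different approach, by gluing, is in \cite{MSZ}. We need a global skeleton for $N>0$ and closed Lagrangians near it. We obtain both from a model in which the Liouville flow is explicit.

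\begin{lemma}\label{lm:cone}
Consider a sequence of points of the torus with $\tau\to0$, and numbers $s_j\ge1$ depending on the point, such that $\zeta_m/s_j$ converges for all $j$ and $m\in A_j$. Then the set $S$ of those $m$ for which the limit is non-zero spans a cone of $\Sigma$.
\end{lemma}

\begin{proof}
Put $b_m=\pi_m(\sum_{m'\in S}m')$. Convexity of $\varphi_j$ gives $\sum_{A_j}b_m\le|S\cap A_j|$. If $S$ does not span a cone, then $g=\sum_S\nu(m)-\sum b_m\nu(m)$ is positive. Hence
\[
\prod_S|\zeta_m|=\tau^g\prod_A|\zeta_m|^{b_m}=o\Bigl(\prod_js_j^{|S\cap A_j|}\Bigr),
\]
contrary to the definition of $S$.
\end{proof}

Put $\eta_m=|\zeta_m|^2$, $\psi=\sum\eta_m$ and $\bT=M^\vee_\bR/2\pi M^\vee$. The map $z\mapsto(\xi,\theta)=(\sum\eta_mm,\arg z)$ identifies the torus with $T^*\bT$. It identifies the Liouville form $\sum\eta_m\,d\theta_m$ of the plurisubharmonic function $\psi$ with the canonical one, where $\theta_m=\langle m,\theta\rangle$. We write $\cZ=\xi\partial_\xi$ for the Liouville field, and $\partial_m$ for the derivative with respect to $\xi$ in the direction $m$.

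Fix a small $\epsilon>0$ depending only on $|A|$. As in the tailoring of \cite{Ab}, take a non-decreasing function $\chi$ with $\eta\chi'(\eta)\le\epsilon$ which is $0$ on some interval $[0,\epsilon_0]$ and $1$ on $[(2|A|)^{-2},\infty)$. Put $w(\eta)=\chi(\eta)\sqrt\eta$. Let $\tpi_m$ be the convolution of $\pi_m$ with an even mollifier of radius $\delta\ll\epsilon_0$. The model is
\begin{align}
X^\flat:=\{F_1=\dots=F_r=1\}\subset T^*\bT,\qquad
F_j:=\sum_{m\in A_j}u_m,\qquad u_m:=w(\tpi_m(\xi))e^{\sqrt{-1}\theta_m}.
\end{align}
One has $\cZ\tpi_m=\tpi_m+O(\delta)$, and $\partial_m\tpi_{m'}=\delta_{mm'}$ on the support of $u_m$. For $c\in\bC$, the Hamiltonian flow of $\Im(\bar cu_m)$ is
\begin{align}\label{eq:ham}
\dot\xi=\Re(\bar cu_m)\,m,\qquad\dot\theta=-w'(\tpi_m)\Im(\bar ce^{\sqrt{-1}\theta_m})\,d\tpi_m.
\end{align}
It fixes $u_{m'}$ for $m'\ne m$, and satisfies $\dot u_m=\kappa_mc$ with $\kappa_m=(ww')(\tpi_m)\ge0$. At a point of $X^\flat$, each $A_j$ contains an $m$ with $|u_m|\ge1/|A|$, and hence with $\kappa_m=1/2$. Thus $X^\flat$ is a symplectic submanifold. Write $\cZ u_m=\mu_mu_m$, where $\mu_m>0$ if $u_m\neq0$. The Liouville field of $X^\flat$ is $\cZ$ minus the Hamiltonian field of $\sum_j\Im(\bar c_jF_j)$, where
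\begin{align}\label{eq:flow}
c_j=\frac{\sum_{A_j}\mu_mu_m}{\sum_{A_j}\kappa_m},\qquad\text{so that}\qquad\dot u_m=\mu_mu_m-\kappa_mc_j\quad(m\in A_j).
\end{align}

\begin{lemma}\label{lm:homotopy}
If $C$ is large and $\tau$ is then chosen small, $\psi|_{X^\circ}$ has no critical point with $\psi\ge C$, and $X^\circ\cap\{\psi\le C\}$ is homotopic through Liouville domains to $X^\flat\cap\{\psi\le C\}$.
\end{lemma}

\begin{proof}
At a critical point there are $\lambda_j\in\bC$ with
\begin{align}\label{eq:crit}
\sum_{m\in A}|\zeta_m|^2m=\sum_j\lambda_j\sum_{m\in A_j}\zeta_mm.
\end{align}
Suppose that there are critical points with $\tau\to0$ and $\psi\to\infty$. Put $s_j=\max(1,\max_{A_j}|\zeta_m|)$. After passing to a subsequence, $\zeta_m/s_j\to\hat\zeta_m$, and the largest $s_j$ has a fixed index $j_0$. The $m$ with $\hat\zeta_m\ne0$ are linearly independent by Lemma \ref{lm:cone}, and each $A_j$ contains one of them. Divide \eqref{eq:crit} by $s_{j_0}^2$. By independence, the numbers $\lambda_js_j/s_{j_0}^2$ stay bounded, and in the limit $|\hat\zeta_m|^2=\lambda\hat\zeta_m$ for all $m\in A_{j_0}$ and some $\lambda$. So the non-zero $\hat\zeta_m$ with $m\in A_{j_0}$ are all equal. Their sum is $\lim1/s_{j_0}=0$, a contradiction.

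Now fix $C$, and embed the torus in $\bC^A$ by $\zeta$. As $\tau\to0$ on $\{\psi\le C\}$, every limit of $\zeta$ is supported on a cone $\sigma$, by Lemma \ref{lm:cone}. The tangent space consists of the vectors $(\langle m,v\rangle\zeta_m)_m$ with $v\in M^\vee_\bC$, so each coordinate vector indexed by $\sigma$ is a limit of tangent vectors. The Liouville field and the Hamiltonian fields on the torus are orthogonal projections of those of $\bC^A$. Therefore, uniformly on $\{\psi\le C\}$,
\begin{align}\label{eq:approx}
\eta_m=\pi_m(\xi)+o(1),\qquad\cZ\eta_m=\eta_m+o(1),\qquad\partial_m\eta_{m'}=\delta_{mm'}+o(1)\ \text{ where }\eta_m\ge\epsilon_0/2.
\end{align}

We deform the equations in two steps, each parametrized by $s\in[0,1]$. First replace $\zeta_m$ by $\chi_s(\eta_m)\zeta_m$, where $\chi_s=1-s+s\chi$. Its differential is $\chi_s\,d\zeta_m+O(\epsilon)$. On the level set, each $A_j$ contains an $m$ with $|\zeta_m|\ge1/|A|$. For this $m$ one has $\chi_s=1$, and the $m$-th coordinate vector is almost tangent to the torus. The complex linear forms $\sum_{A_j}\chi_s\,d\zeta_m$ are therefore uniformly independent on the tangent space, and the level set is symplectic. Next replace $\eta_m$ in $w(\eta_m)e^{\sqrt{-1}\theta_m}$ by $(1-s)\eta_m+s\tpi_m$. By \eqref{eq:approx}, the Poisson relations stated after \eqref{eq:ham} hold up to $o(1)$, so the level set is again symplectic.

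In both steps, the derivatives of the defining functions along $\cZ$ are bounded on the level set, independently of $C$. So the Liouville field of the level set differs from $\cZ$ by a combination of their Hamiltonian fields with bounded coefficients. These fields change $\psi$ at a rate $O(\sqrt\psi)$, while $\cZ\psi=\psi+o(1)$. Hence the Liouville field points outward along $\psi=C$ if $C$ is large.
\end{proof}

From now on $X^\flat$ denotes the completion of this domain. Any two exhausting plurisubharmonic functions on $X^\circ$ give exact symplectomorphic completions \cite[Chapter 11]{CE}, and the Liouville flow moves closed Lagrangians into any neighborhood of the core. It is therefore enough to prove Proposition \ref{pr:large} in $X^\flat$. The normal bundle stays framed by the equations during the homotopy, so the grading is the one induced by the cotangent fibers of $T^*\bT$.

For $\sigma\in\Sigma$ put $\sigma^\perp=\{\theta\mid\theta_m=0\text{ for }m\in A\cap\sigma\}$, and let $\bL=\bigcup_\sigma\sigma\times\sigma^\perp$ be the Lagrangian of Fang--Liu--Treumann--Zaslow \cite{FLTZ}.

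\begin{lemma}
The core of $X^\flat$ is $\fc=\bL\cap X^\flat$.
\end{lemma}

\begin{proof}
The function $\ell=\sum|u_m|$ is at least $r$, with equality exactly when all $u_m\ge0$. By \eqref{eq:flow},
\[
\dot\ell\ge\sum_j\Bigl(\sum_{A_j}\mu_m|u_m|-\Bigl|\sum_{A_j}\mu_mu_m\Bigr|\Bigr),
\]
and the right hand side is positive where $\ell>r$. A bounded forward orbit therefore lies in $\{\ell=r\}$. There $c_j>0$, so \eqref{eq:ham} gives $\dot\theta=0$ and $\dot\xi=\xi-\sum c_ju_mm$. If $\theta_m\ne0$, then $u_m$ vanishes along the whole orbit. Since $\pi_m$ is homogeneous and is constant in every direction $m'$ with $u_{m'}\ne0$, we get $\dot\pi_m=\pi_m$. Boundedness forces $\pi_m=0$, so the orbit lies in $\bL$. Conversely, $\ell=r$ on the compact set $\bL\cap X^\flat$, and the same formulas show that the flow is tangent to its strata.
\end{proof}

The core is the part of $\bL$ lying over the closed $n$-manifold
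\[
\Gamma=\Bigl\{\xi\Bigm|\sum\nolimits_{A_j}w(\tpi_m(\xi))=1\text{ for all }j\Bigr\}.
\]
On each closed cone, interpolate linearly between $\tpi_m$ and $\pi_m$. The level sets remain transverse to all cones, because $\partial_m$ is tangent to every cone on which $u_m\ne0$ at the given point. At the end we obtain a slice for the action of $\bR_{>0}^r$ on $\Omega=\{\varphi_1,\dots,\varphi_r>0\}$ which scales the coordinates $\pi_m$ block by block. So $\Gamma\subset\Omega$ is a stratified homotopy equivalence.

The complement of $\Omega$ is the union of the convex cones $\{\xi_i\ge0\text{ for }i\in I_j\}$. The intersection of all $r$ of them is the origin, and the intersection of fewer has a contractible link. The link of the union is thus homotopy equivalent to $S^{r-2}$. By Alexander duality, $\Gamma$ is an integral homology $n$-sphere.

The functions $\Im F_j$ Poisson commute and vanish on $\bL$. Their flows preserve the strata of $\bL$, and the $j$-th flow changes $\Re F_j$ at a non-zero rate. By the coisotropic neighborhood theorem, the germ of $(T^*\bT,\bL)$ along $X^\flat$ is that of $(X^\flat\times T^*\bR^r,\fc\times\bR^r)$. So microsheaves on $\fc$ are the same as microsheaves on the part of $\bL$ over $\Omega$. We now use two results.
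\begin{itemize}
\item Microsheaves on the part of $\bL$ over the open star of a cone $\sigma$ are ind-coherent sheaves on the corresponding closed stratum of $Y$. Restriction corresponds to $!$-pull-back, and these equivalences glue over unions of closed strata \cite{Ku,GS1,GS2}. For $\Omega$ the union is $Y_0$.
\item Suppose a stably polarized Liouville manifold is homotopic to a Weinstein manifold and has a subanalytic isotropic core. Then its wrapped Fukaya category is opposite to the category of compact microsheaves on the core, and cocores corepresent microstalks \cite[Theorem 1.4]{GPS3}. As in \cite{GS1,Ko}, the required subanalytic model of the core is provided by $\bL$.
\end{itemize}
Together with Grothendieck duality, they give
\begin{align}\label{eq:wrapped}
\perf\mathcal W(X^\flat)\simeq\coh Y_0.
\end{align}
A closed Lagrangian has finite-dimensional Floer cohomology with every object. Since $Y_0$ is Gorenstein, it corresponds to a perfect complex.

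For $k\in\bZ^A$ such that $H_k=\sum k_m\pi_m$ is strictly convex, set
\begin{align}
L_k:=\Bigl\{(\xi,\theta)\Bigm|\xi\in\Gamma,\ \theta=2\pi\sum k_m\,d\tpi_m(\xi)\Bigr\}.
\end{align}
On $L_k$ one has $\theta_m=2\pi k_m$ wherever $u_m\ne0$. Hence $L_k$ is a Lagrangian submanifold of $X^\flat$, contained in $\{\ell=r\}$ and diffeomorphic to $\Gamma$. Such sections go back to \cite{Ab}, and are used for hypersurfaces in \cite{GHHPS}. Let $P_k$ be the perfect complex corresponding to $L_k$.

We first show that $P_k$ is a shifted line bundle. A torus-fixed point of $Y_0$ is given by a maximal cone $\sigma$ meeting $\Omega$. Where all $|u_m|$ with $m\in\sigma$ are at least $1/|A|$, the flow \eqref{eq:flow} is the radial flow centered at $u_m=1/|\sigma\cap A_j|$. The locus $\{\Re u_m=1/|\sigma\cap A_j|\}$ is therefore a disjoint union of cocores indexed by $\sigma^\perp$. They correspond to the simple sheaves at the fixed point. Exactly one of them meets $L_k$, transversely and in one point. So the derived fiber of $P_k$ at every fixed point has total dimension one. The self-extensions of $P_k$ vanish in negative degrees and in degree one, so $P_k$ is invariant under the torus. By semicontinuity all its fibers have dimension at most one, and the claim follows since $Y_0$ is connected.

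Next we identify this line bundle. Let the radius of the mollifier used in $L_k$ tend to zero, keeping $X^\flat$ fixed. This shows that the class of $L_k$ in $H_n(\fc)$ is the slice of the conormal cycle of the polytope with vertices $2\pi\,dH_k|_\sigma$. That conormal cycle is the characteristic cycle of the sheaf mirror to the ample line bundle defined by $H_k$ \cite{FLTZ}. The equivalence of \cite{GPS3} is constructed inside a cotangent bundle, where Euler characteristics on both sides are intersection numbers. It therefore takes homology classes to characteristic cycles. Let $E_k$ be the above ample bundle, with the dualization and the fixed twist coming from $!$-pull-back and Grothendieck duality. Then $P_k$ and $E_k|_{Y_0}$ have the same Euler pairing, up to an overall sign, with every cocore, and hence with every coherent sheaf.

It follows that their ratio has trivial characters at the fixed points and degree zero on the toric curves. It is therefore trivial on every closed stratum. Its spaces of sections over the strata form a rank one local system on $\Gamma$, which is trivial because $H_1(\Gamma;\bZ)=0$. So $P_k\cong E_k|_{Y_0}$ after regrading $L_k$.

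Finitely many line bundles split-generate $\perf Y$ and span $K_0(Y)$ \cite{BH}. After a common twist, they are all of the form $E_k$. Their restrictions split-generate $\perf Y_0$, and Proposition \ref{pr:large} follows.

\section{Hochschild cohomology from toric strata}

Give the fiber coordinates of $Z$ degree two, so that $\deg t_j=2$ and $\deg y_i=2h_i$. The torus $G=M\otimes\bC^\times$ acts on $Z$, with $t_j$ of weight $0$ and $y_i$ of weight $v_i$. Set
\[
R=\bC[[q_0,\dots,q_d]],\qquad q=q_0\cdots q_d,
\]
where $q_i$ has degree $2-2h_i$ and weight $-v_i$. Then $q$ has degree $-2N$ and weight $0$. We consider potentials
\begin{align}\label{eq:family}
W=W_0+\sum_ib_iq_iy_i+\sum_{0<kN<n}c_kq^kt_1^{1+kN},\qquad W_0=-\sum_jt_j,
\end{align}
with $b_i,c_k\in\bC$. They are invariant of degree two and vanish on $Y$. The push-forward of $E_a$ from $Y$ defines a Koszul factorization $K_a$ of $W$, which is $G$-equivariant for a choice of linearization of $E_a$.

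By \cite{Is,Shi}, the category of graded factorizations of $W_0$ is $\coh Y_0$, and the $K_a$ correspond to the $E_a|_{Y_0}$ up to a common twist and shift. Let $\cB$ be an equivariant minimal model for the category formed by these objects. The endomorphism algebra of each object is $H^*(Y_0,\cO)=\bC\oplus\bC[-n]$, in weight zero. Homological perturbation turns the category formed by the $K_a$ over $R$ into a Maurer--Cartan element $\alpha(W)$, without curvature, of
\begin{align}
\fg:=\prod_{\beta\in\bZ_{\ge0}^I}\CC^*(\cB)_{\sum\beta_iv_i}\,q^\beta.
\end{align}
Here the subscript is the weight, $q^\beta=\prod q_i^{\beta_i}$, and degrees include $\deg q^\beta$. Maurer--Cartan elements have degree two.

Every $v\in M^\vee$ is uniquely of the form $\sum\beta_iv_i$ with $\min\beta_i=0$. Put $h(v)=\sum\beta_ih_i$. This is the gauge function of the simplex with vertices $v_i/h_i$.

\begin{proposition}\label{pr:HH}
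\begin{enumerate}
\item $\HH^l(\cB)_v=0$ for $l<2h(v)$.
\item $\HH^{2h_i}(\cB)_{v_i}$ is spanned by $y_i$, and $\HH^1(\cB)_0$ is spanned by the derivations coming from $G$.
\item Suppose that all $b_i$ are non-zero. Let $x$ be a cocycle of even degree $l$ in $\fg/q\fg$, for the differential twisted by $\alpha(W)$. If $l=n$, assume that the length zero component of $x$ vanishes. Then the class of $x$ is a multiple of $t_1^{l/2}$, and it is zero if $l>2n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $IZ$ be the inertia stack of $Z$. Its components are closed toric substacks of $Z$ \cite{BCS}. For $W_0$, or for $W$ with coefficients in $R/(q)$, put
\[
\cC=R\Gamma\bigl(IZ,(\Omega^\bullet,dW\wedge)\bigr).
\]
A $p$-form in cohomological degree $p'$, whose coefficient in a logarithmic basis has degree $e$, is given degree $n+p'-p+e$. The volume form $\vol$ of $Z$ is $t_1\cdots t_r$ times the logarithmic one, and has degree zero.

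The Hochschild--Kostant--Rosenberg theorem for factorizations \cite{Pr,CKS}, together with $\vol$, identifies $\cC$ with the endomorphism complex of the diagonal factorization. The identification is given by local formulas which are equivariant and linear over the coefficients. Acting on the $K_a$, we obtain a map from $\cC$ to the Hochschild complex. It sends $g\vol$ to the class of the function $g$, which up to sign is the derivative of $\alpha(W)$ in the direction $g$. For $W_0$ this map is the restriction $\HH^*(\coh Y_0)\to\HH^*(\perf Y_0)$. It is an isomorphism, since both sides are self-extensions of the diagonal of the Gorenstein stack $Y_0$. Filtering by powers of the $q_i$, we get a quasi-isomorphism $\cC^G\to\fg/q\fg$ for $W$. Complexes of this kind appear in \cite{BM}. We estimate the cohomology by two filtrations.

Let $\rho$ be a non-zero cone in the fan of $Z$, with closed stratum $Z_\rho$. The smallest face of $K$ containing $\rho$ is cut out by the $y_i$ and $t_j$ indexed by proper subsets $I'\subset I$ and $J'\subset\{1,\dots,r\}$. Put $c=|I'|+|J'|$ and $f=\dim Z_\rho-c$. These $c$ functions define a proper toric map $Z_\rho\to\mathbb A^c$, and the remaining $y_i$ and $t_j$ vanish on $Z_\rho$. If $\mathcal I_\rho$ is the ideal of the toric boundary of $Z_\rho$, then toric vanishing and duality give
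\begin{align}\label{eq:strata}
R\Gamma(\cO_{Z_\rho})=\bC[y_{I'},t_{J'}],\qquad
R\Gamma(\mathcal I_\rho)=\prod_{I'}y_i\prod_{J'}t_j\cdot\bC[y_{I'},t_{J'}][-f].
\end{align}
The first filtration of $\Omega^\bullet$ is by vanishing along strata. Its graded pieces are $\bigwedge^\bullet\rho^\perp\otimes\mathcal I_\rho$, one for each stratum of each component of $IZ$. The piece with $\rho=0$ occurs once, and it is a subcomplex. In every piece the differential is a Koszul differential.

Consider first $W_0$ and a weight $v=\sum\beta_iv_i$ with $\min\beta_i=0$. The piece $\rho=0$ has cohomology $y^\beta\otimes\bigwedge^\bullet M_\bC$, starting in degree $2h(v)$. By \eqref{eq:strata}, a piece with $\rho\ne0$ contributes only if $I'=\supp\beta$. It then contributes in degrees at least
\[
n+f-(f+c)+2h(v)+2|J'|\ge2h(v)+n-|\supp\beta|.
\]
Since $n\ge2$, this proves (2). It also proves (1) when $|\supp\beta|\le n$.

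Suppose that $|\supp\beta|>n$. The $t_j$ are square-free monomials in disjoint sets of Cox coordinates. So $\Crit W_0$ is a union of strata of codimension at least $2r$, that is, of dimension at most $n$. At most $n$ of the $y_i$ are non-zero on such a stratum, so $y^\beta$ vanishes on $\Crit W_0$ and acts nilpotently on $H^*(\cC)$. On the other hand, $y^\beta$ maps weight $kv$ isomorphically to weight $(k+1)v$ for $k\ge1$, because it does so on each graded piece. So the weight $v$ part vanishes, and (1) is proved.

We turn to (3). With $\hat y_i=b_iq_iy_i$, one has
\[
S:=\bigl(\cO(Z)\otimes R/(q)\bigr)^G=\bC[\hat y_0,\dots,\hat y_d,t_1,\dots,t_r]/(\hat y_0\cdots\hat y_d),
\]
and $W=\sum\hat y_i-\sum t_j$ modulo $q$. The logarithmic derivatives of $W$ are $d+r$ linear forms, which impose the relations $\hat y_i=H$ and $t_j=a_jH$ for a common element $H$. The quotient is $\bC[H]/(H^{d+1})$, so they form a regular sequence in the Cohen--Macaulay ring $S$. Hence the cohomology of the piece $\rho=0$ is spanned by the classes $t_1^k\vol$. By \eqref{eq:strata}, the cohomology of a piece with $\rho\ne0$ lies in degrees
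\begin{align}\label{eq:lower}
n+f-p+2c\ge n+c.
\end{align}
This proves (3) for $l<n$.

The second filtration comes from the residue resolution of $\Omega^\bullet$ by logarithmic forms on strata. Its pieces are $\bigwedge^p\rho^\perp\otimes\cO_{Z_\rho}$, contributing in degree $n-p+e$. For $\rho\ne0$, the Koszul cohomology has $e=0$ by \eqref{eq:strata}, and so lies in degrees at most $n$. For $l>n$, it follows that $H^l(\cC^G)$ injects into the cohomology $\bC[H]/(H^{d+1})$ of the complex of logarithmic forms on $Z$. The part of degree $l=2k$ is spanned by $H^{k+r}$, which is a non-zero multiple of the image of $t_1^k\vol$. It vanishes for $k>n$. This proves (3) for $l>n$.

It remains to treat $l=n$. Restriction of forms maps $\cC^G$ to $R\Gamma(IY,\Omega^\bullet)$, whose cohomology is $\HH_0(Y)$, placed in degree $n$. The strata with $c=0$ are exactly those contained in $Y$. By \eqref{eq:lower}, it is enough to show that $x$ restricts to zero. For this we may put all $q_i=0$. Then $x\vol$ is a Hochschild homology class of the category of graded factorizations of $W_0$, and restriction of forms is induced by pull-back to $Y$.

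The functor $\hom(K_a,-)$ sends $x\vol$ to a number which depends linearly on the endomorphism of $K_a$ induced by $x$. By assumption this number is zero. By adjunction, the functor is pull-back to $Y$ followed by $\hom(E_a',-)$, where $E'_a$ differs from $E_a$ by a fixed twist and shift. So the restriction of $x$ is orthogonal to the Chern characters of the $E'_a$. These span $\HH_0(Y)$ \cite{BH}, and the Mukai pairing is non-degenerate, so the restriction vanishes.
\end{proof}

\section{Deformations from the coordinate hyperplanes}

Take finitely many pairwise transverse graded Lagrangian integral homology spheres in $X^\circ$. Lift them to the covering defined by $\pi_1(X^\circ)\to M^\vee$, so that Floer generators acquire weights in $M^\vee$. We apply \cite[Theorem 1.1 and Remark 1.2]{AFOOO} with the integrable complex structure. This gives a curved $A_\infty$-category, in which the endomorphism space of a Lagrangian is its cohomology.

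A stable holomorphic polygon has intersection numbers $\beta_i\ge0$ with the $D_i$, even when it has sphere components inside them, because each $D_i$ is ample. These numbers are additive under gluing. A meridian of $D_i$ has class $v_i$, and the volume form vanishes to order $h_i-1$ along $D_i$. So counting polygons with the factor $q^\beta$ defines a category over $R$ which is homogeneous for degree and weight. Since $N\ne0$, the degree and the weight of $q^\beta$ determine $\beta$, and every structure constant is a monomial. The category over $\Lambda$ is recovered by putting $q_i=T^{1/(d+1)}$ and rescaling the generators by their actions.

The curvature of a homology sphere $L$ has weight zero. It is therefore a sum of terms in $q^kH^{2+2kN}(L)$, and can occur only in the top degree, with $n$ even. The obstruction classes of \cite[Theorem C]{FOOO} never lie in the top degree, and $L$ has no odd cohomology in this case. So the curvature vanishes.

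The next lemma is the usual independence of the perturbation scheme in the exact case. We recall the argument, since it connects \cite{AFOOO} with \cite{GPS3}.

\begin{lemma}\label{lm:exact}
Let $I'\subset I$ be non-empty. Putting $q_i=0$ for $i\in I'$, and $q_i=1$ otherwise, gives the corresponding full subcategory of the exact Fukaya category of $U=X\setminus\bigcup_{i\in I'}D_i$.
\end{lemma}

\begin{proof}
By positivity of intersections, the surviving polygons are those contained in $U$. They have no sphere or disk bubbles, and they stay in a compact set by the maximum principle. Replace each Lagrangian by a sequence of small Hamiltonian push-offs in general position. In either theory, the category is the localization of the directed category on these push-offs at the continuation elements, as in \cite[Section 3]{GPS1}. These elements are generators of the one-dimensional groups $HF^0$ between consecutive push-offs.

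The operations of the directed category count rigid polygons with pairwise distinct boundary conditions. One theory perturbs the Kuranishi structure for a constant almost complex structure. The other uses a regular domain-dependent almost complex structure. Join these by a path, and perturb the parametrized moduli spaces relative to the two ends, inductively in the number of push-offs. This gives a pseudo-isotopy, and hence an isomorphism, of the directed categories. It preserves the continuation elements up to scalars, so it passes to the localizations.
\end{proof}

Let $\cA$ be a minimal model of the category formed by the $L_a$ in $X^\circ$. Its deformation over $R$ is a Maurer--Cartan element $\alpha=\sum_iq_i\alpha_i+\cdots$, where $\alpha_i$ is a Hochschild cocycle of degree $2h_i$ and weight $v_i$. For hypersurfaces, the non-vanishing of such classes is proved in \cite{Sh1} by counting disks, and in \cite{GHHPS} through symplectic cohomology. We detect it with two spheres.

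\begin{lemma}\label{lm:nonzero}
The class of $\alpha_i$ in $\HH^*(\cA)$ is non-zero for every $i$.
\end{lemma}

\begin{proof}
Put $U_i=X\setminus\bigcup_{i'\ne i}D_{i'}$. We first construct Lagrangian spheres $L_\pm\subset X^\circ$ with two properties: $HF^*(L_+,L_-)$ in $X^\circ$ is two-dimensional, with weights differing by $v_i$, and $L_\pm$ are isomorphic in $U_i$ up to shift.

Take a generic complete intersection $X'$ of degrees $a_1,\dots,a_{r-1}$, and a point $o\in X'$ lying on the $i$-th coordinate hyperplane and on no other. Let $g_1$ be a generic form of degree $a_r$. Since $a_r\ge2$, a form $g_0$ of the same degree can be given any $2$-jet at $o$. By the Morse lemma, we can arrange that
\[
g_0/g_1=y^2+z_1^2+\dots+z_n^2
\]
in local coordinates on $X'$ in which the hyperplane is $\{y=0\}$. Deform the K\"ahler form within its class so that it is standard near $o$ \cite[Lemma 1.7]{Se4}. For small $\varepsilon>0$, the variety $X'\cap\{g_0=\varepsilon g_1\}$ is transverse to all coordinate strata. For each short embedded path $\gamma$ from $-\sqrt\varepsilon$ to $\sqrt\varepsilon$, it contains the Lagrangian sphere
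\[
\bigl\{y\in\gamma,\ z\in\sqrt{\varepsilon-y^2}\cdot S^{n-1}\bigr\}.
\]
Let $L_\pm$ come from two paths passing on opposite sides of $y=0$. They meet transversely in two points, and the resulting loop links $D_i$ once. They are isotopic in $U_i$ through spheres of the same form. This gives both properties.

The space of transverse complete intersections with a K\"ahler form in our class is connected. Along a path in it, $X^\circ$ and $U_i$ form families of Liouville manifolds of finite type \cite[Section 4]{Se3}. After shrinking by the Liouville flow, we can follow $L_\pm$ by Lagrangian isotopies in $X^\circ$. These isotopies are exact in both families, because the spheres are simply connected. So both properties persist in our $X$.

Add $L_\pm$ to the collection and pass to a minimal model. By Proposition \ref{pr:large}(2) and Morita invariance, this does not change the Hochschild cohomology. Let $x,x'$ be a homogeneous basis of $HF^*(L_+,L_-)$, and let $\check x,\check x'$ be the dual basis of $HF^*(L_-,L_+)$. Put $q_{i'}=0$ for $i'\ne i$. The products $\fm_2(\check x,x)$ and $\fm_2(\check x',x')$ have weight zero and degree $n$, so they have no component along the unit. Since $L_\pm$ are isomorphic in $U_i$, Lemma \ref{lm:exact} shows that one of the other two products does have such a component. Say it is $\fm_2(\check x',x)$. By weight, it is a non-zero multiple of $q_i$ times the unit. Thus $\alpha_i(\check x',x)$ has a non-zero unit component.

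Suppose that $\alpha_i$ is the coboundary of a cochain $\eta$ of weight $v_i$. The length zero part of $\eta$ vanishes by weight, and $\fm_1=0$. So $\alpha_i(\check x',x)$ is a signed sum of $\fm_2(\eta(\check x'),x)$, $\fm_2(\check x',\eta(x))$ and $\eta(\fm_2(\check x',x))$, with the products taken in $X^\circ$. The first two have no unit component, and the third is zero by weight. This is a contradiction.
\end{proof}

Proposition \ref{pr:large} gives an $A_\infty$-isomorphism $\cA\cong\cB$, but says nothing about weights. Compatibility with weights follows from Lemma \ref{lm:nonzero}.

\begin{lemma}\label{lm:weights}
After a permutation of $I$ preserving the $h_i$, the isomorphism $\cA\cong\cB$ can be chosen to match the weights of Hochschild cochains.
\end{lemma}

\begin{proof}
The group of $A_\infty$-automorphisms of $\cB$ fixing the objects is an extension of a linear algebraic group by a pro-unipotent group. Its maximal tori are therefore conjugate. Let $G'$ be the torus generated by $G$ and the rescalings of the objects. We claim that it is maximal. The Lie algebra of a torus containing $G'$ consists of Hochschild $1$-cocycles of weight zero. By Proposition \ref{pr:HH}(2), these come from $G$ up to coboundaries. The linear part of a coboundary is a rescaling, since $\fm_1=0$. A torus acts faithfully through its linear parts, so the claim follows.

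We may thus assume that the torus which defines the weights of $\cA$ acts through $G'$. Rescalings act trivially on Hochschild cochains. So the weights for $\cA$ are the images of the weights for $\cB$ under a homomorphism $\iota\colon M'\to M^\vee$, defined on a subgroup $M'\subset M^\vee$. By Lemma \ref{lm:nonzero} and Proposition \ref{pr:HH}(1), there are $w_i\in M'$ with $\iota(w_i)=v_i$ and $h(w_i)\le h_i$. The $v_i$ generate $M^\vee$, so $\iota$ is bijective. Its inverse is an injective endomorphism of the lattice $M^\vee$ which maps the simplex $\{h\le1\}$ into itself. Comparing volumes, we see that it is a lattice automorphism preserving this simplex. It therefore permutes the primitive vectors $v_i$, preserving the $h_i$.
\end{proof}

After relabeling the $q_i$, we can regard $\alpha$ as a Maurer--Cartan element of $\fg$.

\begin{proposition}\label{pr:versal}
The element $\alpha$ is gauge equivalent to $\alpha(W)$ for some potential \eqref{eq:family} with all $b_i\ne0$.
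\end{proposition}

\begin{proof}
By Proposition \ref{pr:HH}(2) and Lemma \ref{lm:nonzero}, we can choose non-zero $b_i$ so that the linear terms of $\alpha$ and $\alpha(W)$ are cohomologous. We first work modulo $q$, by induction on $|\beta|=\sum\beta_i$. Let $\min\beta_i=0$ and $|\beta|\ge2$, and put $v=\sum\beta_iv_i$. The obstruction to matching the coefficients of $q^\beta$ lies in
\[
\HH^{2h(v)+2-2|\beta|}(\cB)_v,
\]
which is zero by Proposition \ref{pr:HH}(1). So we may assume that $\alpha\equiv\alpha(W)$ modulo $q$.

Suppose now that $\alpha\equiv\alpha(W)$ modulo $q^k$ for some $k\ge1$. Modulo $q^{k+1}$, the difference is $q^kx$, where $x$ is a cocycle of degree $2+2kN$ in the twisted complex $\fg/q\fg$. If $n$ is even, the objects have no odd endomorphisms. Gauge transformations then have no length zero component, so both elements remain without curvature, and the length zero component of $x$ vanishes. If $n$ is odd, the degree of $x$ is not $n$. In both cases Proposition \ref{pr:HH}(3) applies. The class of $x$ is a multiple of $t_1^{1+kN}$, and it is zero if $kN\ge n$. We remove it by changing $c_k$, and remove the remaining coboundary by a gauge transformation congruent to the identity modulo $q^k$. The process converges.
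\end{proof}

\section{Generation from smoothness}

The gauge equivalence of Proposition \ref{pr:versal} is a curved $A_\infty$-isomorphism over $R$. By homogeneity, its coefficients are monomials, and its length zero component on $L_a$ lies in $qR\otimes H^n(L_a)$. Put $q_i=T^{1/(d+1)}$. The length zero components become bounding cochains on the $L_a$. We write $\mathcal L$ for the resulting full subcategory of the Fukaya category.

On the mirror, the morphism complexes between the $K_a$ are perfect over $R$ and commute with the base change to $\Lambda$. Rescale the $y_i$ by factors whose product is one. The potential becomes \eqref{eq:W} with $c_0=\prod b_i$, and $\mathcal L$ is quasi-isomorphic to the category formed by the $K_a$. Factorizations supported on $Y$ are split-generated by push-forwards from $Y$ \cite{Or,Pr}, and the $E_a$ split-generate $\perf Y$. Hence
\begin{align}\label{eq:embed}
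\perf\mathcal L\simeq\mf_0(Z,W).
\end{align}

At a critical point of $W$, all logarithmic derivatives vanish. This means that, for some $H$,
\[
c_0Ty_0=y_1=\dots=y_d=H,\qquad t_j=a_jH\ \ (j>1),\qquad t_1-\sum_k(1+kN)c_kT^kt_1^{1+kN}=a_1H.
\]
Near the origin, the equation of $\overline Z$ then reads $H^{d+1}=\text{(unit)}\cdot H^{d+1+N}$. Since $N>0$, the origin is an isolated solution. So $Y$ has a Zariski neighborhood in which $\Crit W$ is contained in $Y$, and is thus proper. It follows that $\mf_0(Z,W)$ is smooth and proper \cite{Pr,CKS}.

\begin{proof}[Proof of Theorem \ref{th:main}]
We use the automatic generation argument of \cite{Ga,Sa}, together with the following results of \cite{AFOOO}. The closed-open map $\CO\colon\QH^*(X)\to\HH^*(\mathcal L)$ is a unital ring homomorphism, and the open-closed map $\OC$ is its linear dual. By the Cardy relation, $\OC$ takes the Mukai pairing to the Poincar\'e pairing up to sign. If $\CO$ is injective, then it is an isomorphism, $\mathcal L$ split-generates the Fukaya category, and objects with non-zero potential value vanish.

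The kernel $J$ of $\CO$ is a proper ideal. Its orthogonal complement $J^\perp$ is the image of $\OC$, and is a non-zero ideal. The Mukai pairing of a smooth and proper category is non-degenerate \cite{Shk}. So the Poincar\'e pairing is non-degenerate on $J^\perp$, and $J\cap J^\perp=0$.

Since $c_1(X)$ is $-N$ times the hyperplane class, quantum corrections strictly raise the cohomological degree. Multiplying a non-zero class by a suitable class dual to its lowest degree component therefore gives the class of a point. So every non-zero ideal contains that class, and $J=0$. The theorem now follows from \eqref{eq:embed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sg}]
Put $W_{\mathrm{HV}}=\sum y_i-\sum t_j$. At a critical point of $W_{\mathrm{HV}}$ one has $y_i=H$ and $t_j=a_jH$, so the critical value is $-NH$. The singular locus of $\{W_{\mathrm{HV}}=0\}$ therefore lies in $Y$.

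Let $\widehat\cO$ be the completed local ring of $\overline Z_\Lambda$ at the origin. Write $W=\sum\gamma_iy_i-\sum\gamma'_jt_j$ with units $\gamma_i,\gamma'_j\in\widehat\cO$. Since $\Lambda$ is algebraically closed of characteristic zero, there is a unit $\mu$ with $\mu^N=\prod_j(\gamma_j')^{a_j}/\prod_i\gamma_i$. Then $(\gamma_i/\mu,\gamma_j'/\mu)$ is an $\widehat\cO$-valued point of the dense torus of $Z$. Multiplication by it is an automorphism of $Z\times_{\overline Z}\operatorname{Spec}\widehat\cO$, and it pulls $W_{\mathrm{HV}}$ back to $W/\mu$. The two zero loci thus have isomorphic formal neighborhoods along $Y$. As a $\bZ$-graded category, $\mf_0(Z,W)$ is the idempotent-completed singularity category of $\{W=0\}$ with support in $Y$, and it depends only on this formal neighborhood \cite{Or,Pr}.
\end{proof}

\end{document}
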